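\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\init}{\mathrm{in}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\wt}[1]{\langle #1\rangle}
\newcommand{\Nrm}[2]{\|#1\|_{#2}}
\newcommand{\cD}{\mathcal D}
\newcommand{\sD}{\mathsf D}
\newcommand{\sT}{\mathsf T}
\newcommand{\step}[1]{\smallskip\noindent\textbf{\textit{Step #1.}}}

\title[Stability of Vacuum at the Critical Exponent]{Stability of Vacuum for the Boltzmann and Landau Equations at the Critical Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
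We prove that \textbf{all} sufficiently small data give rise to global classical solutions of the Boltzmann equation with angular cutoff and of the Landau equation in $\R^3$ at the exponent $\gamma=-2$, the first one for which dispersion no longer makes the collision frequency integrable in time. The data only need finitely many derivatives and polynomial decay, and no lower bound is assumed. We also prove that the solutions scatter and that, in contrast with the case $\gamma>-2$, the scattering state is a Gaussian function of the position for each velocity. The proof combines the propagation of Eulerian moments with an almost monotonicity of the Fisher information at each point of the expanding gas.
\end{abstract}

\maketitle

\renewcommand{\contentsname}{Table of Contents}
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The phase space density $f=f(t,x,v)\geq0$ of a gas with binary collisions, where $(x,v)\in\R^3\times\R^3$, solves
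\begin{equation}\label{eq:kin}
\partial_tf+v\cdot\nabla_xf=Q(f,f),\qquad f(0)=f^\init .
\end{equation}
For short range interactions, the collision operator is
\begin{equation}\label{eq:B}\tag{Boltzmann}
Q(f,g)=\int_{\R^3}\int_{\mathbb S^2}|v-v_*|^\gamma\,b\big(\sigma\cdot\tfrac{v-v_*}{|v-v_*|}\big)\,(f'_*\,g'-f_*\,g)\dd\sigma\dd v_* .
\end{equation}
Here $f_*$, $f'_*$ and $g'$ are the values at $v_*$, $v_*'$ and $v'$, with $v',v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma$. The kernel $b\geq0$ satisfies Grad's cutoff assumption $0<\int_{\mathbb S^2}b\dd\sigma<\infty$. When grazing collisions dominate, one uses instead
\begin{equation}\label{eq:L}\tag{Landau}
Q(f,g)=\nabla_v\cdot\int_{\R^3}|v-v_*|^{\gamma+2}\,\Pi(v-v_*)\,\big(f_*\nabla g-g\,(\nabla f)_*\big)\dd v_*,
\end{equation}
where $\Pi(z)$ is the orthogonal projection on $z^\perp$.

In this paper, we are interested in the stability of vacuum, that is, in the global existence and the behavior of small solutions. In a cloud which expands freely, the density is of order $t^{-3}$ and the relative velocities at a given point are of order $t^{-1}$. The collision frequency is therefore of order $t^{-3-\gamma}$, which is integrable exactly when $\gamma>-2$.

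For the \ref{eq:B} operator, the theory starts with the work of Illner and Shinbrot \cite{IS} on hard spheres. It was extended in \cite{Ham,BT,AG}, and a scattering theory was built by Bardos, Gamba, Golse and Levermore \cite{BGGL}. For the \ref{eq:L} operator, the stability of vacuum was proved by Luk \cite{Luk} for $\gamma\in(-2,0)$ and by Chaturvedi \cite{Cha2} for $\gamma\in[0,1)$. See \cite{Cha1,HL} for the Boltzmann equation without cutoff. All these works treat the collisions as a perturbation of free transport, and all require $\gamma>-2$. The restriction is discussed in \cite[Remark~1.2]{Luk}.

For $\gamma\leq-2$, two results on the Landau equation have appeared very recently. Chaturvedi and Luk \cite{CL} proved the linear stability of traveling Maxwellians for very soft potentials. Li \cite{Li} showed that solutions near vacuum thermalize ``leaf by leaf'' for very soft and Coulomb potentials. That work uses more than finitely many derivatives in $v$, and leaves open whether finite regularity is enough when $\gamma\leq-2$.

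Here, we settle the case $\gamma=-2$ for both operators, for all small data of finite regularity. To our knowledge, this is the first stability theorem for the vacuum which assumes nothing but smallness in a finite order norm and lies outside the range where the collision frequency is integrable.

Our starting point is the method used by Lafleche \cite{Laf} for the Hartree and Vlasov equations, which has roots in \cite{Per,DR}. The change of velocity $v\mapsto v-x/t$ commutes with the interaction, so that the \emph{Eulerian moments}, the moments of $x-tv$, obey a closed differential inequality. An interpolation with a norm controlled by the flow then turns these moments into decay. In \cite{Laf}, this norm is a conserved Lebesgue or Schatten norm, and the time factor in the differential inequality is integrable. In our case the time factor is $1/t$, so the moments may grow like a power of $t$, and everything rests on keeping this power small for all times. We show that it is bounded by the Fisher information in the velocity variable, and that this quantity is almost nonincreasing at each point of the expanding gas.

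We rely on the monotonicity of the Fisher information for homogeneous equations, due to Guillen and Silvestre \cite{GS} and to Imbert, Silvestre and Villani \cite{ISV}. The role of $\sup_v\int|v-v_*|^\gamma f_*$ as a stability rate goes back to Fournier and Gu\'erin \cite{FG}. The weight used in Section~\ref{sec:Landau} is a linearized form of the relative entropy, which was used for the homogeneous Landau equation in \cite{Tab}.

\subsection{Main results}

We write $\wt Z=\sqrt{1+|Z|^2}$, and for a function $h$ of $Z\in\R^6$ we set
\[
\Nrm hn:=\max_{|\alpha|\leq n}\ \sup_{Z\in\R^6}\ \wt Z^n\,|\partial^\alpha h(Z)| .
\]
The solution in the frame of free transport is $f^\sharp(t,x,v):=f(t,x+tv,v)$. The Fisher information of a function $h\geq0$ on $\R^3$ is $i(h):=4\int|\nabla\sqrt h|^2=\int|\nabla h|^2/h$. From now on, $\gamma=-2$ and $Q$ is either the \ref{eq:B} or the \ref{eq:L} operator. Constants may depend on $b$.

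\begin{theorem}\label{th:global}
There is an integer $N$ with the following property. For every $\kappa>0$ there exist $\eps_0,C>0$ such that, if $f^\init\in C^N(\R^6)$ is nonnegative and
\[
\eps:=\Nrm{f^\init}N\leq\eps_0,
\]
then Equation~\eqref{eq:kin} has a unique global classical solution $f\geq0$ for which $\Nrm{f^\sharp(t)}{30}$ is locally bounded. For all $t\geq0$ and $x\in\R^3$, it satisfies
\begin{align}
\Nrm{f^\sharp(t)}{30}&\leq C\eps\,(1+t)^\kappa,\label{eq:growth}\\
\int_{\R^3}f(t,x,v)\dd v&\leq C\eps\,(1+t)^{-3},\qquad i\big(f(t,x,\cdot)\big)\leq C\eps\,(1+t)^{-1}.\label{eq:decay}
\end{align}
If $f^\init$ is a Schwartz function, then so is $f(t)$ for every $t$.
\end{theorem}

\begin{remark}
The data may vanish on any set, and in particular they may be compactly supported. The two rates in \eqref{eq:decay} are those of free transport. We did not try to optimize $N$.
\end{remark}

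\begin{remark}
The equation is invariant under $f\mapsto\eps^{-1}f(t/\eps,x/\eps,v)$. Hence, for any $F\geq0$ with $\Nrm FN<\infty$, the concentrated datum $F(x/\eps,v)$ gives a global solution when $\eps$ is small, whatever the amplitude of $F$.
\end{remark}

Each particle undergoes infinitely many collisions. Our second result describes their cumulated effect.

\begin{theorem}\label{th:asympt}
Let $f$ be given by Theorem~\ref{th:global} with $\kappa$ small enough. Then $f^\sharp(t)$ converges in $L^1(\R^6)$ as $t\to\infty$ to a function of the form
\[
f_+(x,v)=\frac{n(v)}{(2\pi T(v))^{3/2}}\,\exp\Big(-\frac{|x-X(v)|^2}{2\,T(v)}\Big),
\]
with $n\geq0$ and $T>0$. Moreover, for $\psi\in\{1,x_1,x_2,x_3,|x|^2\}$ and every $v\in\R^3$,
\begin{equation}\label{eq:moments_limit}
\Big|\int_{\R^3}(f_+-f^\init)(x,v)\,\psi(x)\dd x\Big|\leq C\eps^2\wt v^{-4}.
\end{equation}
\end{theorem}

For $\gamma\in(-2,0)$, the scattering state of the Landau equation differs from the datum by $O(\eps^{3/2})$, see \cite[Theorem~1.3]{Luk}. This fails at the critical exponent.

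\begin{cor}\label{cor:nonpert}
Let $F\geq0$ with $\Nrm FN<\infty$. Let $\mathcal MF(\cdot,v)$ be the isotropic Gaussian function with the same moments $1,x,|x|^2$ as $F(\cdot,v)$, or $0$ if $F(\cdot,v)=0$. If $f^\init=\eps F$, then $\eps^{-1}f_+\to\mathcal MF$ in $L^1(\R^6)$ as $\eps\to0$. In particular, $\Nrm{f_+-f^\init}{L^1}$ is of order $\eps$ unless $F=\mathcal MF$.
\end{cor}

\begin{remark}
We do not treat $\gamma<-2$, nor the Boltzmann equation without cutoff. Our argument does not extend to $\gamma<-2$, since the Fisher information then no longer controls $\sup_v\int|v-v_*|^\gamma f_*$.
\end{remark}

We finally recall the result on homogeneous equations that we shall use.

\begin{theorem}[Guillen \& Silvestre \cite{GS}, Imbert, Silvestre \& Villani \cite{ISV}]\label{th:Fisher}
Let $\gamma=-2$. For every positive, smooth and rapidly decaying function $h$ on $\R^3$, the derivative of $i$ at $h$ in the direction $Q(h,h)$ is nonpositive, that is,
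\begin{equation}\label{eq:Fisher}
\int_{\R^3}2\,\nabla\log h\cdot\nabla Q(h,h)-|\nabla\log h|^2\,Q(h,h)\leq0 .
\end{equation}
\end{theorem}

In \cite{GS} this is proved for $|\gamma|\leq\sqrt{19}$. In \cite{ISV} it is proved for $|\gamma|\leq2\sqrt{\Lambda_b}$, where $\Lambda_b$ is the best constant of a functional inequality on the sphere, together with the bound $\Lambda_b\geq d-2$ for every kernel $b$ in dimension $d$. For $d=3$, this covers $\gamma=-2$ for all $b$.

\section{Free Transport}

We use the self-similar position and the Eulerian velocity as new variables:
\[
\tau=\log(1+t),\qquad y=\frac x{1+t},\qquad w=(1+t)\,v-x,\qquad g(\tau,y,w)=f(t,x,v).
\]
The variable $w$ is constant along free trajectories. At fixed $(t,x)$, it is obtained from $v$ by a translation and a dilation, which multiplies $Q$ by $(1+t)^{-3-\gamma}=(1+t)^{-1}$. Equation~\eqref{eq:kin} thus becomes
\begin{equation}\label{eq:g}
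Dg=Q(g,g),\qquad\text{where }D:=\partial_\tau+e^{-\tau}\,w\cdot\nabla_y
\end{equation}
and where $Q$ now acts on $w$. We also have
\begin{equation}\label{eq:sharp}
f^\sharp(t,x,v)=g\big(\tau,\,v-e^{-\tau}(v-x),\,v-x\big),
\end{equation}
so that $\Nrm{f^\sharp(t)}n$ and $\Nrm{g(\tau)}n$ are equivalent, uniformly in time. Following \cite{Li}, we call \emph{leaves} the functions $g(\tau,y,\cdot)$. Unless otherwise stated, integrals, Lebesgue norms and $\nabla$ refer to the variable $w$, while $\partial^\alpha=\partial_y^{\alpha_y}\partial_w^{\alpha_w}$. Since $Q$ commutes with translations, $\partial^\alpha Q(h_1,h_2)$ is given by the Leibniz formula.

We write $z=w-w_*$ and $J(h_1,h_2):=\iint|h_1(w)|\,|h_2(w_*)|\,|z|^{-2}\dd w\dd w_*$. The inequalities of Hardy and Sobolev give, for $h\geq0$,
\begin{equation}\label{eq:Hardy}
\sup_w\int\frac{h_*}{|z|^2}\dd w_*\leq i(h),\qquad\Nrm h{L^3}+\Nrm{\nabla h}{L^{3/2}}\leq C\,i(h).
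\end{equation}
Hardy's inequality in $L^1$, applied twice, and the Hardy--Littlewood--Sobolev inequality give
\begin{equation}\label{eq:J}
\begin{aligned}
J(h_1,h_2)&\leq C\,\Nrm{h_1}{W^{2,1}}\Nrm{h_2}{L^1},\\
J(h_1,h_2)&\leq C\,\Nrm{h_1}{L^{3/2}}\Nrm{\nabla h_2}{L^1}\leq C\,\Nrm{\nabla h_1}{L^1}\Nrm{\nabla h_2}{L^1}.
\end{aligned}
\end{equation}
For the \ref{eq:B} operator, the conservation of energy in a collision implies that for $k\geq0$
\begin{equation}\label{eq:QB}
\Nrm{\wt w^kQ(h_1,h_2)}{L^1}\leq C_k\big(J(\wt w^kh_1,h_2)+J(h_1,\wt w^kh_2)\big).
\end{equation}
The same holds with the weight $\wt{(y,w)}^k$, for any fixed $y$. The \ref{eq:L} operator can be written
\[
Q(h_1,h_2)=\nabla\cdot\big(A[h_1]\nabla h_2-B[h_1]\,h_2\big)=A[h_1]:\nabla^2h_2+c[h_1]\,h_2,
\]
with $A[h]=\Pi*h$, $B[h]=\nabla\cdot A[h]=-2\frac z{|z|^2}*h$ and $c[h]=2|z|^{-2}*h$.

The Eulerian moments are
\[
L_k:=\iint_{\R^6}g\,\big(\wt y^k+\wt w^k\big)\dd y\dd w .
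\]
The following interpolation inequality converts them into pointwise decay.

\begin{lem}\label{lem:interp}
For $g\geq0$, $n\geq1$ and $k=n(n+7)$, one has $\Nrm gn\leq C_n\big(L_k+\Nrm g{C^{n+1}(\R^6)}\big)$.
\end{lem}

\begin{proof}
For $|\alpha|\leq n$ and $r\leq1$, we have $|\partial^\alpha g(Z)|\leq Cr^{-6-n}\Nrm g{L^1(B_r(Z))}+Cr\Nrm g{C^{n+1}}$. We take $r=\wt Z^{-n}$.
\end{proof}

Since $g$ may vanish, we will often replace it by $g+\eta\mu$, where $\eta>0$ is small and
\[
\mu(w):=\wt w^{-8}.
\]
The next lemma shows that this costs a positive power of $\eta$. It is in the spirit of the higher order Glaeser inequalities of \cite{GG}. Recall Glaeser's inequality: $|\nabla u|^2\leq2u\,\Nrm{\nabla^2u}{L^\infty}$ for $u\geq0$.

\begin{lem}\label{lem:reg}
There exist $\theta\in(0,\frac14]$ and $C>0$ such that the following holds. Let $g\geq0$ be a function on $\R^3$, $\eta>0$, $W=g+\eta\mu$ and $K\geq\Nrm{g/\mu}{C^3}+\eta$. Then $i(W)\leq CK$ and
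\begin{align}
\eta\int\wt w^{-4}\big(1+|\nabla\log W|^2\big)&\leq C\,\eta^\theta K^{1-\theta},\label{eq:reg1}\\
\Big(\eta\int\frac{|\nabla^2g|^2}W\Big)^{1/2}&\leq C\,\eta^\theta K^{1-\theta},\label{eq:reg2}\\
i(g)-i(W)&\leq C\,\eta^\theta K^{1-\theta}.\label{eq:reg3}
\end{align}
\end{lem}

\begin{proof}
By homogeneity we may assume $K=1$. The function $u=W/\mu$ satisfies $u\geq\eta$, $\Nrm u{C^3}\leq1$ and $|\nabla u|^2\leq Cu$, which already gives $i(W)\leq C$. Let $\chi=\wt w^{-4}$, $0<\theta\leq\frac14$ and
\[
X=\int\chi\,|\nabla^2u|^2\,u^{-2\theta},\qquad Y=\int\chi\,|\nabla u|^4\,u^{-2-2\theta}.
\]
We integrate by parts and use $|\nabla\chi|\leq C\chi$ and $|\nabla u|\leq Cu^{1/2}$. With $C$ independent of $\theta$, this gives
\begin{align*}
(1+2\theta)\,Y&=\int u^{-1-2\theta}\,\nabla\cdot\big(\chi|\nabla u|^2\nabla u\big)\leq C+C\sqrt{XY},\\
X&=-\sum_{j,l}\int\partial_ju\ \partial_l\big(\chi\,u^{-2\theta}\partial_j\partial_lu\big)\leq C+C\theta\sqrt{XY}.
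\end{align*}
Hence $Y\leq C(1+X)$, and $X+Y\leq C$ once $\theta$ is fixed small enough.

Inequality~\eqref{eq:reg1} follows from $\eta|\nabla u|^2u^{-2}\leq\eta^\theta|\nabla u|^2u^{-1-\theta}$ and the bound on $Y$. Inequality~\eqref{eq:reg2} follows from $|\nabla^2g|^2/W\leq C\mu\,(1+|\nabla^2u|^2/u)$, from $\eta/u\leq\eta^{2\theta}u^{-2\theta}$ and from the bound on $X$. Finally, \eqref{eq:reg1} implies $|\frac{\mathrm d}{\mathrm ds}i(g+s\mu)|\leq Cs^{\theta-1}$ for $0<s\leq\eta$. Integrating and using Fatou's lemma, we get \eqref{eq:reg3}.
\end{proof}

\section{Propagation of moments and regularity}

\subsection{Short time estimate}

We first recall Oleinik's theory of degenerate parabolic equations, see \cite[Section~3.2]{SV}. Consider
\[
\partial_\tau u=\mathsf a:\nabla^2u+\mathsf b\cdot\nabla u+\mathsf c\,u+S
\]
on $\R^d$, where $\mathsf a$ is a nonnegative symmetric matrix. Assume that $\mathsf a$, $\mathsf b$, $\mathsf c$, $S$ and $u(0)$ are bounded with all their space derivatives, and continuous in time. Then there is a unique solution in the same class, it is nonnegative if $u(0)$ and $S$ are, and
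\begin{multline}\label{eq:Oleinik}
\Nrm{u(\tau)}{C^n}\leq C\Nrm{u(0)}{C^n}+C\int_0^\tau\Big(\Nrm{\mathsf a}{C^2}\Nrm u{C^n}+\sum_{j=3}^n\Nrm{\mathsf a}{C^j}\Nrm u{C^{n+2-j}}\\
+\sum_{j=1}^n\Nrm{\mathsf b}{C^j}\Nrm u{C^{n+1-j}}+\sum_{j=0}^n\Nrm{\mathsf c}{C^j}\Nrm u{C^{n-j}}+\Nrm S{C^n}\Big),
\end{multline}
with $C=C(n,d)$. This is the maximum principle for $\sum_{|\alpha|\leq n}|\partial^\alpha u|^2$. The only terms which are not bounded directly are those with exactly one derivative on $\mathsf a$. They are absorbed thanks to Oleinik's inequality $|\partial\mathsf a:M|^2\leq C\Nrm{\mathsf a}{C^2}\operatorname{Tr}(M\mathsf aM)$ for symmetric matrices $M$.

\begin{prop}\label{prop:local}
For every Schwartz datum $g(0)\geq0$, Equation~\eqref{eq:g} has a maximal solution $g\geq0$, continuous on $[0,T^*)$ with values in the Schwartz space. If $T^*<\infty$, then $\Nrm{g(\tau)}{30}$ is unbounded. Nonnegative solutions for which $\Nrm g{30}$ is locally bounded are unique.
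\end{prop}

\begin{proof}
\step{1. Boltzmann operator} Let $N_{n,k}(g)=\sum_{|\alpha|\leq n}\Nrm{\wt Z^k\partial^\alpha g}{L^1(\R^6)}$ with $Z=(y,w)$, and let $n\geq12$. In each term of the Leibniz formula, one factor carries at most $n/2$ derivatives. We bound it in $L^\infty_yW^{2,1}_w$ by Sobolev's embedding, which uses at most $n/2+5\leq n-1$ derivatives. By \eqref{eq:J} and \eqref{eq:QB}, we get
\begin{equation}\label{eq:algebra}
N_{n,k}(Q(g,g))\leq C\big(N_{n,k}(g)\,N_{n-1,0}(g)+N_{n-1,k}(g)\,N_{n,0}(g)\big),
\end{equation}
and the corresponding bilinear estimate. Free transport is bounded for these norms, so Picard's iteration gives a local solution. For $k=0$ and $n>12$, the bound \eqref{eq:algebra} is linear in the highest norm, and it is linear in the weighted norms once the unweighted ones are known. Hence all the norms stay finite as long as $N_{12,0}(g)$ does. The sign is preserved, as usual, by including the loss term in the linear part. Uniqueness follows from the $L^1$ estimate of the difference of two solutions.

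\step{2. Landau operator} We solve iteratively $Dg^{j+1}=Q(g^j,g^{j+1})$. For $k\geq4$, the function $u=\wt Z^kg^{j+1}$ solves a degenerate parabolic equation on $\R^6$. Its drift $e^{-\tau}w\cdot\nabla_y$ is removed by the change of variable $y\mapsto y+e^{-\tau}w$. Setting $[g]_l=\Nrm{\wt Z^4g}{C^l}$, we have $\Nrm{A[g]}{C^l}+\Nrm{c[g]}{C^l}\leq C[g]_l$. So \eqref{eq:Oleinik} gives, for $n\geq2$,
\[
\Nrm{u(\tau)}{C^n}\leq C\Nrm{u(0)}{C^n}+C\int_0^\tau\Big(\Nrm u{C^n}+\sum_{l=2}^n[g^j]_l\,\Nrm u{C^{n+2-l}}\Big).
\]
For $k=4$ and $n=2$, this bounds $[g^j]_2$ on a time interval independent of $j$. For $k=4$ and $n\geq3$ the inequality is linear in the highest norms, and for $k>4$ it is linear in $u$. All the norms are thus controlled as long as $[g^j]_2$ is. The maximum principle for differences, in the norm $[\,\cdot\,]_0$, gives the convergence of the scheme and the uniqueness.
\end{proof}

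\subsection{Boundedness of the Fisher information}

We may assume that $\kappa\leq\theta/8$. Until the end of Section~\ref{sec:Landau}, $g\geq0$ is a Schwartz solution of \eqref{eq:g} on $[0,T]$ such that, for some $\delta\in(0,1]$,
\begin{equation}\label{eq:H}
\Nrm{g(\tau)}{40}\leq\delta\,e^{\kappa\tau}\qquad\text{for }\tau\in[0,T].
\end{equation}
On a single leaf, the transport term $e^{-\tau}w\cdot\nabla_yg$ is then a source of size $\delta e^{-\tau/2}$, together with its derivatives up to order $30$.

Constants $C$ are independent of $\delta$, $T$ and $y$, while constants $C_\delta$ may depend on $\delta$. We say that a quantity is \emph{tempered} if it is bounded by $C_\delta\,e^{C\delta\tau}$, uniformly in $y$. Sums and products of tempered quantities are tempered. By Gronwall's Lemma, so is any $X\geq0$ with $X(0)\leq C_\delta$ such that $\dot X-(C\delta+C_\delta e^{-\tau/4})X$ has a tempered upper bound.

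\begin{prop}\label{prop:Fisher}
Assume \eqref{eq:H}, and let $W=g+\delta e^{-\tau/2}\mu$. Then on every leaf
\begin{equation}\label{eq:leaf}
\int g+i(W)+i(g)\leq C\delta .
\end{equation}
Moreover, the Eulerian moments satisfy $L_k(\tau)\leq C_kL_k(0)\,e^{C_k\delta\tau}$ for every $k\geq1$.
\end{prop}

\begin{proof}
\step{1. Mass} For $\psi\in\{1,w_1,w_2,w_3,|w|^2\}$ we have $\int Q(g,g)\psi=0$. Hence
\begin{equation}\label{eq:cons}
\Big|\partial_\tau\int g\,\psi\Big|\leq C\delta\,e^{-\tau/2}\wt y^{-4},
\end{equation}
which gives the bound on $\int g$.

\step{2. Fisher information} With $\eta=\delta e^{-\tau/2}$, we have $\partial_\tau W=Q(W,W)+R$, where
\[
R=-e^{-\tau}w\cdot\nabla_yg-\tfrac12\eta\mu-\eta\,\big(Q(g,\mu)+Q(\mu,g)+\eta\,Q(\mu,\mu)\big).
\]
We claim that
\begin{equation}\label{eq:R}
|R|+|\nabla R|\leq C\,\eta\,e^{\kappa\tau}\wt w^{-4}.
\end{equation}
For the \ref{eq:L} operator, this is immediate from \eqref{eq:H}. For the \ref{eq:B} operator, \eqref{eq:J} and \eqref{eq:QB} bound the last three terms, multiplied by $\wt w^4$, in $W^{4,1}(\R^3)\subset W^{1,\infty}(\R^3)$.

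Inequality~\eqref{eq:Fisher} holds for $h=We^{-s|w|^2}$ with $s>0$. Since $\nabla\log W$ is bounded at each fixed time, it also holds for $h=W$ by dominated convergence. Using \eqref{eq:R} and then \eqref{eq:reg1} with $K=C\delta e^{\kappa\tau}$, we obtain
\begin{align*}
\partial_\tau\,i(W)&\leq\int2\,|\nabla\log W|\,|\nabla R|+|\nabla\log W|^2|R|\\
&\leq Ce^{\kappa\tau}\eta^\theta K^{1-\theta}\leq C\delta\,e^{(2\kappa-\theta/2)\tau}.
\end{align*}
The right-hand side is integrable because $\kappa\leq\theta/8$. By Lemma~\ref{lem:reg}, $i(W)\leq C\delta$ initially, hence for all times. The bound on $i(g)$ follows from \eqref{eq:reg3}.

\step{3. Eulerian moments} By \eqref{eq:Hardy} and \eqref{eq:leaf}, $\sup_w\int g_*\,(1+|z|^{-2})\dd w_*\leq C\delta$. This implies
\[
\int Q(g,g)\wt w^k\leq C_k\delta\int g\,\wt w^k .
\]
For the \ref{eq:B} operator we use \eqref{eq:QB}. For the \ref{eq:L} operator, we write the left-hand side as $\int g\,(A[g]:\nabla^2+2B[g]\cdot\nabla)\wt w^k$. Collisions do not affect the moments in $y$, and $|w\cdot\nabla_y\wt y^k|\leq C_k(\wt y^k+\wt w^k)$. Therefore $\dot L_k\leq C_k(\delta+e^{-\tau})L_k$.
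\end{proof}

It remains to prove that the derivatives of $g$ are tempered. For both operators we proceed in two stages. Low order derivatives are estimated on each leaf, with the transport as a source. The induction is then on
\[
|\alpha|_*:=|\alpha_w|+3\,|\alpha_y| .
\]
Derivatives of any order are estimated in norms integrated in $y$, for which the transport loses no derivative. Both stages use, for $\alpha\neq0$ and $h=\partial^\alpha g$, the equation
\begin{equation}\label{eq:h}
\sD h=Q(g,h)+Q(h,g)+\sum_{0<\beta<\alpha}\binom\alpha\beta Q(\partial^\beta g,\partial^{\alpha-\beta}g)+S_\alpha .
\end{equation}
In the first stage, $\sD=\partial_\tau$ and $S_\alpha=-e^{-\tau}\partial^\alpha(w\cdot\nabla_yg)$. In the second, $\sD=D$ and $S_\alpha=-e^{-\tau}[\partial^\alpha,w\cdot\nabla_y]\,g$. The latter is $e^{-\tau}$ times a sum of derivatives of order $|\alpha|$, with one more derivative in $y$ than $h$.

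\subsection{Boltzmann case}

\begin{prop}\label{prop:B}
Assume \eqref{eq:H} for the \ref{eq:B} operator. Let $n\geq0$ and assume that $\Nrm{g(0)}{n+8}\leq\eps\leq1$. Then $\eps^{-1}\Nrm g{W^{n,1}(\R^6)}$ is tempered.
\end{prop}

\begin{proof}
By \eqref{eq:Hardy}, \eqref{eq:QB} and \eqref{eq:leaf}, on each leaf
\begin{equation}\label{eq:Blin}
\Nrm{Q(g,h)}{L^1}+\Nrm{Q(h,g)}{L^1}\leq C\delta\,\Nrm h{L^1}.
\end{equation}

\step{1. Estimate on a leaf} We show by induction on $m\leq30$ that $\ell_m:=\sum_{|\alpha|_*=m}\Nrm{\partial^\alpha g}{L^1}$ is tempered. The case $m=0$ is contained in \eqref{eq:leaf}. Let $|\alpha|_*=m$ and $0<\beta<\alpha$.

If $|\beta|_*\geq2$ and $|\alpha-\beta|_*\geq2$, then \eqref{eq:J} gives
\[
J(\partial^\beta g,\partial^{\alpha-\beta}g)\leq C\,\Nrm{\nabla\partial^\beta g}{L^1}\Nrm{\nabla\partial^{\alpha-\beta}g}{L^1}.
\]
Both factors are of order at most $m-1$, hence tempered. Otherwise, one of the two multi-indices, say $\beta$, is a single derivative in $w$. Then by \eqref{eq:Hardy} and \eqref{eq:J}
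\[
J(\partial^\beta g,\partial^{\alpha-\beta}g)\leq C\,i(g)\,\Nrm{\nabla\partial^{\alpha-\beta}g}{L^1}\leq C\delta\,\ell_m .
\]
Together with \eqref{eq:Blin} and $\Nrm{S_\alpha}{L^1}\leq Ce^{-\tau/2}$, this shows that $\dot\ell_m-C\delta\ell_m$ has a tempered upper bound. In particular, $\Nrm{\partial^\alpha g}{L^1}$ is tempered for $|\alpha|\leq10$.

\step{2. Integrated estimate} We prove the statement by induction on $n$. For $n=0$ it is the conservation of mass. Let $|\alpha|=n$. In each term of the sum in \eqref{eq:h}, both factors are of order at most $n-1$, and one of them is of order at most $n/2$. The norm of the latter in $L^\infty_yW^{2,1}_w$ is tempered. This follows from Step~1 if $n\leq16$, and from Sobolev's embedding and the induction hypothesis if $n>16$. By \eqref{eq:J} and \eqref{eq:Blin}, the quantity $E=\sum_{|\alpha|=n}\Nrm{\partial^\alpha g}{L^1(\R^6)}$ thus satisfies
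\[
\dot E\leq C(\delta+e^{-\tau})\,E+\sT\,\eps
\]
with $\sT$ tempered. We conclude by Gronwall's Lemma.
\end{proof}

\subsection{Landau case}\label{sec:Landau}

The difficulty is now the term $Q(h,g)$ in \eqref{eq:h}. It contains $\nabla^2g$, for which no uniform bound is available. The diffusion cannot absorb it in the usual norms, since $A[g]$ has no lower bound. We will see that in a norm with weight close to $1/g$, this term is controlled by $i(g)$ alone.

By \eqref{eq:Hardy}, \eqref{eq:leaf} and the bounds $|\nabla^j\Pi(z)|\leq C|z|^{-j}$, we have on each leaf
\begin{equation}\label{eq:coef}
\Nrm{A[g]}{C^2_w}+\Nrm{c[g]}{L^\infty}\leq C\delta .
\end{equation}

\begin{lem}\label{lem:C3}
Assume \eqref{eq:H} for the \ref{eq:L} operator. Then $a_n:=\Nrm{g/\mu}{C^n_w}$ is tempered for $n\leq3$.
\end{lem}

\begin{proof}
On a leaf, $u=g/\mu$ solves a degenerate parabolic equation on $\R^3$ with
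\[
\mathsf a=A[g],\qquad\mathsf b=2A[g]\nabla\log\mu,\qquad\mathsf c=c[g]+A[g]:\nabla^2\mu/\mu,
\]
and with a source bounded by $Ce^{-\tau/2}$ in $C^3$. By \eqref{eq:Oleinik} and \eqref{eq:coef}, $a_0$ is tempered.

Let $1\leq n\leq3$. We have $\Nrm{A[g]}{C^n}+\Nrm{c[g]}{C^{n-1}}\leq Ca_{n-1}$. To bound $\nabla^nc[g]$, we cut the kernel $|z|^{-2}$ smoothly at a radius $r$ and integrate by parts once in the outer region. This gives
\[
\Nrm{\nabla^nc[g]}{L^\infty}\leq C\,(r\,a_n+r^{-1}a_{n-1}).
\]
In \eqref{eq:Oleinik} this quantity is only multiplied by $a_0$, and we choose $r=\delta/(1+a_0)$. We get
\[
a_n(\tau)\leq C+C\int_0^\tau\Big(\delta\,a_n+a_{n-1}^2+\delta^{-1}(1+a_0)^2a_{n-1}+e^{-s/2}\Big)\dd s,
\]
and the result follows by induction.
\end{proof}

Let $K=C_\delta e^{C\delta\tau}$ be an upper bound for $a_3+1$. We fix $\eta=\eta_0e^{-C_1\delta\tau}$, with $C_1$ large and independent of $\delta$, and with $\eta_0=\eta_0(\delta)\leq\delta$ small, so that
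\begin{equation}\label{eq:eta}
\eta^\theta K^{1-\theta}\leq\delta\qquad\text{for all }\tau\geq0 .
\end{equation}
We assume that $\delta$ is small enough to have $C_1\delta\leq\frac14$. In the rest of this section $W=g+\eta\mu$, and on each leaf we set
\[
\Nrm hW^2=\int\frac{h^2}W,\qquad\cD(h)=\int W\,A[g]\nabla\frac hW\cdot\nabla\frac hW,\qquad|h|_j^2=\sum_{l\leq j}\int\frac{|\nabla^lh|^2}\mu .
\]
Since $\eta\mu\leq W\leq K\mu$, the norms $\Nrm\cdot W$ and $|\cdot|_0$ are equivalent up to tempered factors.

\begin{lem}\label{lem:energy}
Let $h$ and $u$ be Schwartz functions on a leaf and let $\phi=h/W$. For $\sD\in\{\partial_\tau,D\}$,
\begin{align}
\int Q(g,h)\,\phi-\frac12\int\phi^2\,\sD W&\leq-\cD(h)+(C\delta+C_\delta e^{-\tau/4})\,\Nrm hW^2,\label{eq:e1}\\
\int Q(h,g)\,\phi&\leq\frac12\,\cD(h)+C\delta\,\Nrm hW^2 .\label{eq:e2}
\end{align}
Moreover, if $\partial$ is a first order derivative in $y$ or $w$ and $I_\partial=\int|\partial g|^2/g$, then
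\begin{equation}\label{eq:e3}
\Big|\int\phi\,A[\partial g]:\nabla^2u\Big|\leq I_\partial^{1/2}\,\Nrm{\nabla u}W\,\big(\cD(h)^{1/2}+C\delta^{1/2}\Nrm hW\big).
\end{equation}
Finally, for all $h_1,h_2$,
\begin{equation}\label{eq:e4}
|Q(h_1,h_2)|_0\leq C\,|h_1|_0\,|h_2|_2 .
\end{equation}
\end{lem}

\begin{proof}
\step{1. Diffusion} An integration by parts gives
\[
\int Q(g,h)\,\phi=-\cD(h)+\frac12\int Q(g,W)\,\phi^2 .
\]
By \eqref{eq:g}, $Q(g,W)-DW=\eta\,Q(g,\mu)+C_1\delta\eta\mu$, which is at most $C\delta W$ by \eqref{eq:coef}. If $\sD=\partial_\tau$, there is the additional term $e^{-\tau}w\cdot\nabla_yg$, bounded by $Ce^{-\tau/2}\mu\leq C_\delta e^{-\tau/4}W$. This proves \eqref{eq:e1}.

\step{2. Nonlocal term} We split $h=g\phi+\eta\mu\phi$ inside the diffusion matrix, so that
\[
\int Q(h,g)\,\phi=\int\phi\,c[h]\,g+\int\phi\,A[\eta\mu\phi]:\nabla^2g+\int\phi\,A[g\phi]:\nabla^2g .
\]
The first term is at most
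\[
2\iint WW_*\,\frac{|\phi|\,|\phi_*|}{|z|^2}\leq2\,\Nrm hW^2\,\sup_w\int\frac{W_*}{|z|^2}\dd w_*\leq C\delta\,\Nrm hW^2 .
\]
For the second one, $\Nrm{A[\eta\mu\phi]}{L^\infty}\leq C\Nrm{\eta\mu\phi}{L^1}\leq C\eta^{1/2}\Nrm hW$. By \eqref{eq:reg2} and \eqref{eq:eta}, this term is at most
\[
C\eta^{1/2}\,\Nrm{\nabla^2g}W\,\Nrm hW^2\leq C\delta\,\Nrm hW^2 .
\]
The third term equals $-\int A[g\phi]\nabla g\cdot\nabla\phi-\int\phi\,B[g\phi]\cdot\nabla g$. By the Cauchy--Schwarz inequality in $(w,w_*)$, it is at most
\[
\Big(\iint g_*\phi_*^2\,\frac{|\nabla g|^2}g\Big)^{\frac12}\Big[\Big(\iint gg_*\,|\Pi(z)\nabla\phi|^2\Big)^{\frac12}+2\Big(\iint\frac{g\,\phi^2\,g_*}{|z|^2}\Big)^{\frac12}\Big].
\]
Since $g\leq W$, this is bounded by $i(g)^{1/2}\Nrm hW\,\big(\cD(h)^{1/2}+2\,i(g)^{1/2}\Nrm hW\big)$. With \eqref{eq:leaf}, we obtain \eqref{eq:e2}.

\step{3. Commutators} The integral in \eqref{eq:e3} equals $-\int A[\partial g]\nabla u\cdot\nabla\phi-\int\phi\,B[\partial g]\cdot\nabla u$. The Cauchy--Schwarz inequality in $w_*$ gives
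\[
|A[\partial g]\,\xi\cdot\xi'|\leq I_\partial^{1/2}\,|\xi|\,\big(A[g]\xi'\cdot\xi'\big)^{1/2},\qquad|B[\partial g]|\leq2\,I_\partial^{1/2}\,i(g)^{1/2},
\]
and \eqref{eq:e3} follows. Inequality~\eqref{eq:e4} follows from $\Nrm{A[h_1]}{L^\infty}+\Nrm{c[h_1]}{L^6}\leq C|h_1|_0$ and $\Nrm{\mu^{-1/2}h_2}{L^3}\leq C|h_2|_1$.
\end{proof}

\begin{prop}\label{prop:L}
Assume \eqref{eq:H} for the \ref{eq:L} operator. Let $n\geq0$ and assume that $\Nrm{g(0)}{n+8}\leq\eps\leq1$. If $\delta$ is small enough, depending only on $n$, then $\eps^{-1}\Nrm g{H^n(\R^6)}$ is tempered.
\end{prop}

\begin{proof}
For $h=\partial^\alpha g$ and $\phi=h/W$, we start from
\[
\frac12\int\sD\Big(\frac{h^2}W\Big)=\int\phi\,\sD h-\frac12\int\phi^2\,\sD W
\]
and insert Equation~\eqref{eq:h}. By \eqref{eq:e1} and \eqref{eq:e2}, the terms $Q(g,h)$, $Q(h,g)$ and $\sD W$ contribute at most
\[
-\tfrac12\cD(h)+(C\delta+C_\delta e^{-\tau/4})\Nrm hW^2 .
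\]
The remaining dissipation absorbs all occurrences of $\cD(h)$ coming from \eqref{eq:e3}. Any other term $\Sigma$ of the equation contributes at most $\delta\Nrm hW^2+\delta^{-1}\Nrm\Sigma W^2$.

\step{1. Estimate on a leaf} We take $\sD=\partial_\tau$ and show by induction on $m\leq30$ that $E_m:=\sum_{|\alpha|_*=m}\Nrm{\partial^\alpha g}W^2$ is tempered. The case $m=0$ follows from Lemma~\ref{lem:C3}. Let $|\alpha|_*=m$ and $0<\beta<\alpha$.

$\bullet$ If $|\beta|_*\geq3$, we use \eqref{eq:e4}. The factors $|\partial^\beta g|_0$ and $|\partial^{\alpha-\beta}g|_2$ only involve orders at most $m-1$, so they are tempered.

$\bullet$ If $|\beta|_*\leq2$, then $\partial^\beta$ consists of one or two derivatives in $w$. The term $c[\partial^\beta g]\,\partial^{\alpha-\beta}g$ has a tempered norm, since $\Nrm{c[\partial^\beta g]}{L^\infty}\leq Ca_2$. The term $A[\partial^\beta g]:\nabla^2\partial^{\alpha-\beta}g$ contributes $C\delta E_m$, up to a small part of the dissipation. For $|\beta|=1$ this follows from \eqref{eq:e3} with $I_\partial\leq i(g)\leq C\delta$, and for $|\beta|=2$ from \eqref{eq:coef}.

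Finally $|S_\alpha|_0\leq C$ by \eqref{eq:H}. Hence $\dot E_m-(C\delta+C_\delta e^{-\tau/4})E_m$ has a tempered upper bound, which completes the induction.

In particular, $|\partial^\alpha g|_0$ is tempered for $|\alpha|\leq10$. By Sobolev's embedding, $\sup_w\mu^{-1/2}|\partial^\beta g|$ is tempered for $|\beta|\leq2$. Since $\mu^{1/2}$ is integrable, the quantities
\begin{equation}\label{eq:lowcoef}
\Nrm{A[\partial^\beta g]}{L^\infty},\qquad\Nrm{c[\partial^\beta g]}{L^\infty},\qquad I_{\partial_y}
\end{equation}
are tempered for $|\beta|\leq2$. For the last one we use Glaeser's inequality in the variable $y$.

\step{2. Integrated estimate} We take $\sD=D$, integrate in $y$, and set
\[
E_{n,j}=\sum_{|\alpha|=n,\ |\alpha_y|=j}\ \int_{\R^3}\Nrm{\partial^\alpha g}W^2\dd y,
\]
with $E_{n,j}=0$ if $j<0$ or $j>n$. We prove by induction on $n$ that $\eps^{-2}E_{n,j}$ is tempered. Initially $E_{n,j}\leq C_\delta\eps^2$. For $n=0$, the claim follows from \eqref{eq:e1} with $h=g$. Let now $|\alpha|=n$, $|\alpha_y|=j$ and $0<\beta<\alpha$. We denote by $\sT$ tempered functions.

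$\bullet$ If $|\beta|\geq3$, we use \eqref{eq:e4}. Both factors involve at most $n-1$ derivatives, and one of them involves at most $n/2+1$ derivatives. The supremum in $y$ of the latter is tempered. This follows from Step~1 if $n\leq18$, and from the embedding $H^2(\R^3_y)\subset L^\infty$ and the induction hypothesis if $n>18$. These terms thus contribute $\delta E_{n,j}+\sT\eps^2$.

$\bullet$ If $|\beta|\leq2$, the term $c[\partial^\beta g]\,\partial^{\alpha-\beta}g$ also contributes $\delta E_{n,j}+\sT\eps^2$, by \eqref{eq:lowcoef}. It remains to consider $A[\partial^\beta g]:\nabla^2\partial^{\alpha-\beta}g$. If $\beta_y=0$, it contributes $C\delta E_{n,j}$ as in Step~1. If $\beta_y\neq0$, we use \eqref{eq:lowcoef}, together with \eqref{eq:e3} when $|\beta|=1$. The derivatives of $g$ which then appear are of order $n$, but they have fewer than $j$ derivatives in $y$. The contribution is $C\delta E_{n,j}+\sT\,(E_{n,j-1}+E_{n,j-2})$.

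Adding the contribution of $S_\alpha$, we arrive at
\[
\dot E_{n,j}\leq(C\delta+C_\delta e^{-\tau/4})\,E_{n,j}+\sT\,\big(E_{n,j-1}+E_{n,j-2}+\eps^2\big)+Ce^{-\tau}E_{n,j+1},
\]
where we may assume that $\sT=C_\delta e^{C\delta\tau}\geq1$. Let $\lambda=\delta/\sT$, which is nonincreasing and at most $1$, and let $E=\sum_j\lambda^jE_{n,j}$. Then
\[
\dot E\leq\big(C\delta+C_\delta e^{-\tau/4}+Ce^{-\tau}\lambda^{-1}\big)\,E+C\,\sT\eps^2 .
\]
For small $\delta$ we have $e^{-\tau}\lambda^{-1}\leq C_\delta e^{-\tau/4}$. Hence $\eps^{-2}E$ is tempered. Since $\lambda^{-1}$ is tempered, so is each $\eps^{-2}E_{n,j}$.
\end{proof}

\subsection{Global estimate}

\begin{proof}[\textbf{Proof of Theorem~\ref{th:global}}]
Let $k=40\cdot47$ and $N=k+7$. Assume first that $f^\init$ is a Schwartz function, and let $g$ be the maximal solution of Proposition~\ref{prop:local}. Then $\Nrm{g(0)}N+L_k(0)\leq C\eps$.

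Suppose that \eqref{eq:H} holds on $[0,T]$, with $\delta$ small. We apply Proposition~\ref{prop:B} or Proposition~\ref{prop:L} with $n=47$. By Sobolev's embedding, $\eps^{-1}\Nrm g{C^{41}(\R^6)}$ is tempered. By Proposition~\ref{prop:Fisher}, so is $\eps^{-1}L_k$. Lemma~\ref{lem:interp} then gives
\begin{equation}\label{eq:improved}
\Nrm{g(\tau)}{40}\leq C_\delta\,\eps\,e^{C\delta\tau}\qquad\text{on }[0,T].
\end{equation}
We fix $\delta$ such that $C\delta\leq\kappa$. We then fix $\eps_0$ such that $C_\delta\eps_0\leq\delta/2$ and such that \eqref{eq:H} holds strictly at $\tau=0$. With this choice, \eqref{eq:improved} improves \eqref{eq:H} by a factor $2$. By continuity, \eqref{eq:improved} holds on $[0,T^*)$, and so $T^*=\infty$.

Hypothesis \eqref{eq:H} now holds for all times with $\delta$ replaced by $C\eps$. Hence so do \eqref{eq:leaf} and \eqref{eq:cons}. This proves \eqref{eq:growth}, by \eqref{eq:sharp}. It also proves \eqref{eq:decay}, because $\int f\dd v=(1+t)^{-3}\int g\dd w$ and $i(f(t,x,\cdot))=(1+t)^{-1}\,i(g(\tau,y,\cdot))$.

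A general $f^\init$ is approximated, by truncation and mollification, by nonnegative functions in $C_c^\infty$ whose norm $\Nrm\cdot N$ is at most $C\eps$. After reducing $\eps_0$, the corresponding solutions satisfy the above bounds uniformly. By the equation and the Arzel\`a--Ascoli theorem, a subsequence converges for the norm $\Nrm\cdot{39}$, locally uniformly in time. The limit is a classical solution, and it satisfies the same bounds, by Fatou's lemma for the Fisher information. Uniqueness is part of Proposition~\ref{prop:local}.
\end{proof}

\subsection{Application to the large time behavior}

We write $w,w_*=\bar w\pm r\sigma$, with $r>0$ and $\sigma\in\mathbb S^2$. Both operators have the weak form
\begin{equation}\label{eq:weak}
\int Q(g,g)\,\varphi=\frac12\iint r^{-2}\,gg_*\ \mathcal B(\varphi+\varphi_*)\dd w\dd w_*,
\end{equation}
where $\mathcal B$ acts on $\sigma$ at fixed $(\bar w,r)$. For the \ref{eq:L} operator, $\mathcal B$ is the Laplacian of the sphere. For the \ref{eq:B} operator,
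\[
\mathcal BF(\sigma)=\frac14\int_{\mathbb S^2}b(\sigma\cdot\sigma')\,\big(F(\sigma')-F(\sigma)\big)\dd\sigma' .
\]
In both cases, $\mathcal B$ acts on the spherical harmonics of degree $l$ as the multiplication by a number $-\lambda_l$, with $\lambda_0=0$ and $\inf_{l\geq1}\lambda_l>0$. In the second case, this follows from the Funk--Hecke formula, because the Legendre polynomials satisfy $P_l<1$ and $P_l\to0$ on $(-1,1)$.

Let $F=hh_*$, and let $\langle\cdot\rangle_\sigma$ denote the average over $\sigma$. The entropy dissipation $\mathcal E(h)=-\int Q(h,h)\log h$ is bounded from below by the Dirichlet form of $\mathcal B$ at $\sqrt F$. Therefore
\begin{equation}\label{eq:gap}
\mathcal E(h)\geq c\iint r^{-2}\,\big|\sqrt F-\langle\sqrt F\rangle_\sigma\big|^2\dd w\dd w_* .
\end{equation}
We also need the following inequality of Povzner type.

\begin{lem}\label{lem:Povzner}
Let $M_k=\int g\,|w|^k$. There exist $c,C>0$ such that
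\[
\int Q(g,g)\,|w|^6\leq-c\,M_0M_4+CM_2^2 .
\]
\end{lem}

\begin{proof}
With $e=|\bar w|^2+r^2=\frac12(|w|^2+|w_*|^2)$, we have $|w|^6+|w_*|^6=2e^3+24\,e\,r^2(\bar w\cdot\sigma)^2$. So \eqref{eq:weak} gives
\[
\int Q(g,g)\,|w|^6=12\lambda_2\iint gg_*\ e\,\Big(\tfrac13|\bar w|^2-(\bar w\cdot\sigma)^2\Big).
\]
If $|w_*|\leq|w|/100$, then $\bar w$ and $\sigma$ are almost parallel, and the last bracket is at most $-c|w|^2$. The symmetric statement holds as well. In the remaining region, $|w|$ and $|w_*|$ are comparable. In all cases, the product of $e$ and the bracket is at most $-c(|w|^4+|w_*|^4)+C|w|^2|w_*|^2$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{th:asympt}}]
We may assume $\eps>0$. We use the bound $\Nrm g{30}\leq C\eps e^{\kappa\tau}$, as well as \eqref{eq:leaf}, \eqref{eq:cons} and \eqref{eq:R} with $\delta=C\eps$.

\step{1. Convergence on a leaf} Fix $y$. In this step, constants may depend on $y$ and $\eps$. By \eqref{eq:cons}, the mass, momentum and energy of the leaf have limits. If the limiting mass is zero, then $g\to0$ in $L^1$ and we set $M_y=0$. Assume that it is positive.

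Let $W=g+\delta e^{-\tau/2}\mu$ and $H(W)=\int W\log W$. By \eqref{eq:R} and the bound $|\log W|\leq C(1+\tau+\log\wt w)$,
\[
\partial_\tau H(W)+\mathcal E(W)=O(e^{-\tau/4}).
\]
Since the mass and the energy are bounded, $H(W)$ is bounded from below. Hence $H(W)$ has a limit and $\int_0^\infty\mathcal E(W)\dd\tau<\infty$.

By Lemma~\ref{lem:Povzner}, $\partial_\tau M_6+cM_4\leq C$ for large $\tau$, so the time averages of $M_4$ are bounded. There is thus a sequence $\tau_j\to\infty$ along which $M_4$ is bounded and $\mathcal E(W)\to0$. By \eqref{eq:leaf}, $\sqrt W$ is bounded in $H^1$. Up to a subsequence, $W(\tau_j)$ therefore converges to some $M_y$ in $L^1(\wt w^2\dd w)\cap L^2$, and $H(W(\tau_j))\to H(M_y)$.

By \eqref{eq:gap}, $M_y(w)M_y(w_*)$ does not depend on $\sigma$. By Boltzmann's characterization of equilibria \cite[Chapter~3]{CIP}, $M_y$ is a Maxwellian. Its moments are the limiting ones. As $H(W)$ and the moments of $W$ converge along the whole family $\tau\to\infty$, we deduce that $\int W\log(W/M_y)\to0$. By the Csisz\'ar--Kullback inequality, $g(\tau,y,\cdot)\to M_y$ in $L^1$.

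\step{2. Scattering} By \eqref{eq:cons}, $\int g\leq C\eps\wt y^{-4}$. So $g(\tau)$ converges to $M_y(w)$ in $L^1(\R^6)$, by dominated convergence. By \eqref{eq:sharp},
\begin{equation}\label{eq:shift}
|f^\sharp(t,x,v)-g(\tau,v,v-x)|\leq C\eps\,e^{(\kappa-1)\tau}\wt{(x,v)}^{-29}.
\end{equation}
Hence $f^\sharp(t)$ converges in $L^1(\R^6)$ to $f_+(x,v):=M_v(v-x)$, which has the announced form.

\step{3. Moments of the limit} With $w=v-x$, we have
\[
\partial_\tau f^\sharp=Q(g,g)(\tau,v-e^{-\tau}w,w).
\]
The function $\psi(x)=\psi(v-w)$ is a collision invariant in $w$, so that $\int Q(g,g)(\tau,v,w)\,\psi(v-w)\dd w=0$. Moreover,
\[
|\nabla_yQ(g,g)|\leq C\,\Nrm g{30}^2\,\wt{(y,w)}^{-15}.
\]
This is immediate for the \ref{eq:L} operator, and it follows from \eqref{eq:algebra} and Sobolev's embedding for the \ref{eq:B} operator. Therefore
\[
\Big|\partial_\tau\int f^\sharp\,\psi\dd x\Big|\leq C\eps^2e^{(2\kappa-1)\tau}\wt v^{-4}.
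\]
By \eqref{eq:shift} and Step~1, $\int f^\sharp\psi\dd x$ tends to $\int f_+\psi\dd x$. An integration in time gives \eqref{eq:moments_limit}.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:nonpert}}]
Fix $v$. By \eqref{eq:moments_limit}, the moments of the Gaussian function $\eps^{-1}f_+(\cdot,v)$ converge to those of $F(\cdot,v)$. Hence $\eps^{-1}f_+(\cdot,v)\to\mathcal MF(\cdot,v)$ in $L^1(\R^3)$. The masses of these functions are at most $C\wt v^{-4}$, and we conclude by dominated convergence.
\end{proof}

\end{document}
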